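\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EEE}{\mathscr{E}}
\newcommand{\HHH}{\mathscr{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\diw}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\d}{\,{\rm d}}

\title[The Signorini problem for curved elastic bodies]{The free boundary in the Signorini problem\\ for curved and inhomogeneous elastic bodies}
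\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a unique continuation theorem and quasi-monotonicity formulas for the frictionless contact problem of isotropic linear elasticity, for bodies of any analytic shape with analytic moduli, loads and obstacle. We deduce that the whole free boundary is rectifiable, of codimension two, and has locally finite Minkowski content. In particular, the boundary of the contact region of a three-dimensional body has locally finite length.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The free boundary of the scalar thin obstacle problem has been studied in depth over the past two decades \cite{AC,ACS,GP,FS18,FS22,AFS}. In particular, Focardi and Spadaro proved that for analytic obstacles it is rectifiable and has locally finite measure. Much less is known about the problem in elasticity from which the scalar model originates, posed by Signorini \cite{Si} and solved in the weak sense by Fichera \cite{Fi}. In this paper we prove that the same structure theorem holds for an isotropic elastic body of arbitrary analytic shape, which need not be homogeneous.

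Let $\Omega\subset\R^{n+1}$, $n\geq1$, be a bounded open set with outer normal $\nu$, and let $\Sigma\subset\partial\Omega$ be the part of its boundary where contact may occur. We consider the energy
\[
\mathcal{E}(v):=\int_\Omega\Big(\mu|e(v)|^2+\frac\lambda2(\diw v)^2-\langle f,v\rangle\Big)\d X,
\qquad e(v):=\tfrac12(\nabla v+\nabla v^T),
\]
on the set
\[
\mathcal{K}_\psi:=\big\{v\in W^{1,2}(\Omega;\R^{n+1}):\ \langle v,\nu\rangle\leq\psi\text{ on }\Sigma\big\}.
\]
The functions $\lambda,\mu,f$ are bounded and measurable, and we assume that
\begin{itemize}
\item[(H1)] $\Sigma$ is connected and relatively open, and near each of its points $\Omega$ is, in suitable Cartesian coordinates, the epigraph of a real analytic function;
\item[(H2)] $\lambda$ and $\mu$ are real analytic near $\Sigma$, with $\mu>0$ and $\lambda+\mu>0$;
\item[(H3)] $f$ is real analytic near $\Sigma$, and $\psi$ is real analytic on $\Sigma$.
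\end{itemize}
Set $\sigma(v):=2\mu e(v)+\lambda(\diw v)\Id$. We call $u\in\mathcal K_\psi$ a \emph{solution} if
\begin{equation}\label{e:VI}
\int_\Omega\langle\sigma(u),e(v-u)\rangle\d X\geq\int_\Omega\langle f,v-u\rangle\d X
\end{equation}
for all $v\in\mathcal K_\psi$ such that $v-u$ has compact support in $\Omega\cup\Sigma$. Minimizers of $\mathcal E$ are solutions, whatever conditions are imposed on $\partial\Omega\setminus\Sigma$.

The \emph{gap} $g:=\psi-\langle u,\nu\rangle$ and the \emph{pressure} $p:=-\langle\sigma(u)\nu,\nu\rangle$ are nonnegative on $\Sigma$, and $gp=0$. The contact set is $\Lambda_u:=\{g=0\}$, and the free boundary $\Gamma_u$ is its boundary in $\Sigma$. When $g$ and $p$ are continuous, $\Gamma_u$ is contained in
\[
Z_u:=\{X\in\Sigma:\ g(X)=p(X)=0\}.
\]

\begin{theorem}\label{t:main}
Assume (H1)--(H3), and let $u$ be a solution of \eqref{e:VI}. Then $u$ is $C^{1,1/2}$ up to the boundary near every point of $\Sigma$. Moreover, either $Z_u=\Sigma$, in which case $\Gamma_u=\emptyset$, or the following hold:
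\begin{itemize}
\item[(i)] $Z_u$ has locally finite $(n-1)$-dimensional Minkowski content. That is, for every compact set $\mathcal C\subset\Sigma$ there is $C>0$ such that
\[
\mathcal L^{n+1}\big(\{X\in\R^{n+1}:\dist(X,Z_u\cap\mathcal C)<r\}\big)\leq Cr^2\qquad\text{for all }r\in(0,1);
\]
\item[(ii)] $Z_u$ is countably $\HH^{n-1}$-rectifiable.
\end{itemize}
In all cases $\Gamma_u$ is rectifiable with locally finite $\HH^{n-1}$ measure, and $\Lambda_u$ has locally finite perimeter in $\Sigma$.
\end{theorem}

The regularity theory for \eqref{e:VI} was started by Kinderlehrer \cite{Ki}, whose paper also contains a detailed study of plane bodies. Schumann \cite{Sc} proved $C^{1,\alpha}$ regularity in all dimensions by reducing the problem to the boundary. For a flat boundary and constant moduli, Andersson \cite{An} obtained the optimal $C^{1,1/2}$ regularity and the smoothness of the free boundary near nondegenerate points. He also observed that curved boundaries can be handled by perturbation, so the first assertion of Theorem~\ref{t:main} was expected. R\"uland and Shi \cite{RS22} reduced the flat homogeneous problem to the obstacle problem for the half-Laplacian, to which the scalar theory, including \cite{FS18,FS22}, applies. To our knowledge, for curved or inhomogeneous bodies with $n\geq2$ it was not known even that $\HH^n(\Gamma_u)=0$.

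There are two difficulties in the general case. First, the reduction to the boundary gives an equation $g=Kp+h$ in which $K$ agrees with $(-\Delta)^{-1/2}$ only to leading order. The remainder is nonlocal, and it is only one derivative smoother than $g$. Treating it as an obstacle gives no information at points of high vanishing order. Second, points of infinite order have to be excluded, and for this analyticity is necessary (cf.\ Remark~\ref{r:final}).

We overcome the first difficulty with the idea used by Andreucci and Focardi \cite{AF} for the classical obstacle problem with H\"older coefficients. One works with the Weiss energy \cite{We} of the \emph{frozen} problem, and estimates its derivative by comparing the solution with the homogeneous extension of its trace. The perturbation then only has to be small in energy, and it is never differentiated. We apply this at each point and scale to a scalar function with trace $g$ whose normal derivative is close to $p$. From the resulting Weiss formulas, for all homogeneities as in \cite{GP}, we obtain a frequency formula. This last passage was used for almost minimizers in \cite{JP,JPS}. The conclusion then follows by the method of Naber and Valtorta \cite{NV}, in the form developed for frequency functions in \cite{DMSV,FS18}.

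The main new ingredient deals with the second difficulty, and it also controls the nonlocal errors. We show that \emph{all} the iterated Laplacians $\Delta_x^kK(x,y)$ of the kernel of $K$ are positive, in a neighbourhood that does not depend on $k$ (Lemma~\ref{l:positive}). Since $p\geq0$, this gives a doubling inequality and a strong unique continuation theorem. The mechanism is that of Pringsheim's theorem on power series with positive coefficients. For related uses of signed test functions see the frequency gaps in \cite{FrS}, and for weak unique continuation for analytic nonlocal operators see \cite{Li}.

The paper is organized as follows. Section~\ref{s:prel} contains the reduction to the boundary, the positivity lemma and the optimal regularity. The quasi-monotonicity formulas are proved in Section~\ref{s:mon}, and Theorem~\ref{t:main} in Section~\ref{s:fb}.

\section{Preliminaries}\label{s:prel}

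\subsection{Notation and known results}
We assume $n\geq2$ until the proof of Theorem~\ref{t:main}. Points of $\R^{n+1}$ are written $X=(x,t)$ or $Y=(y,t)$, and $\R^n$ is identified with $\{t=0\}$. We denote by $B_r(x)$ the open balls of $\R^n$, by $B_r^+$ the upper half ball of $\R^{n+1}$ centred at the origin, and by $\partial^+B_r$ its spherical boundary. A \emph{test function} in $B_r^+$ is an element of $W^{1,2}(B_r^+)$ vanishing near $\partial^+B_r$.

We set $K_0(Y):=c_n|Y|^{1-n}$ and $K_0q(Y):=\int_{\R^n}K_0(Y-z)q(z)\d z$. The constant $c_n>0$ is such that the harmonic function $K_0q$ satisfies $-\partial_tK_0q=q$ on $\R^n$. Its trace is $(-\Delta)^{-1/2}q$, and its Dirichlet energy in $\{t>0\}$ is $\int qK_0q\d z$.

Besides the calculus of classical pseudodifferential operators, we use two regularity results.
\begin{itemize}
\item[(R1)] Under (H1) and (H2), consider a $W^{1,2}$ solution of the linear Lam\'e system with analytic body force and prescribed traction on an open part of $\Sigma$. It is analytic up to that part if the traction is analytic, and $C^{1,\alpha}$ if the traction is $C^{0,\alpha}$ (see \cite{ADN} and \cite[Chapter~6]{Mo}).
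\item[(R2)] Let $\BB(x)$ be smooth, symmetric and positive definite. Let $W$ solve the scalar Signorini problem for $\diw_x(\BB\nabla_x\,\cdot\,)+\partial_t^2$ in a half ball, with an obstacle of class $C^{1,\alpha}$, $\alpha\in(0,1)\setminus\{\frac12\}$. Then $W$ is $C^{1,\min\{\alpha,1/2\}}$ in smaller half balls, with norm bounded by a constant times the sum of $\|W\|_{L^2}$ and the $C^{1,\alpha}$ norm of the obstacle (\cite[Theorem~1]{RS17}, after even reflection).
\end{itemize}

\subsection{Reduction to a boundary equation}
Fix a point of $\Sigma$ and take it as the origin. We may assume that locally $\Omega=\{t>\phi(x)\}$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. We flatten $\Sigma$ by the map $(x,t)\mapsto(x,t+\phi(x))$, keeping the Cartesian components of $u$. The bilinear form in \eqref{e:VI} becomes $\int\langle\A\nabla u,\nabla\zeta\rangle$, where $\A(X)$ is analytic and $\A(0)$ is the isotropic tensor with moduli $\lambda(0),\mu(0)$. By \eqref{e:VI} there is a nonnegative measure $p\in H^{-1/2}_{\rm loc}$ such that
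\begin{equation}\label{e:weak}
\int\langle\A\nabla u,\nabla\zeta\rangle\d X=\int\langle f,\zeta\rangle\d X-p\big(\langle\nu,\zeta\rangle\big)
\end{equation}
for all vector valued test functions $\zeta$ in a small half ball. This $p$ is the pressure multiplied by the area element. For a cut-off function $0\leq\eta\leq1$, the variations with $\langle\nu,\zeta\rangle=\pm\eta g$ are admissible, so that $p(\eta g)=0$.

The next proposition is a quantitative form of Schumann's reduction. The summation of the symbol follows the usual scheme for analytic pseudodifferential operators \cite{BK}. We give the proof because the bound on the degrees is essential for us.

\begin{proposition}\label{p:kernel}
There are $\delta,C>0$ and a kernel
\begin{equation}\label{e:K}
K(x,y)=\sum_{\gamma\in\mathbb N_0^n}\sum_{m\geq0}y^\gamma H_{\gamma,m}(x-y),\qquad x\neq y\in B_\delta,
\end{equation}
with the following properties, where $j:=|\gamma|+m$.
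\begin{itemize}
\item[(a)] $H_{\gamma,m}(z)=|z|^{m+1-n}P_{\gamma,m}(z/|z|)+Q_{\gamma,m}(z)\log|z|$. Here $P_{\gamma,m}$ is a polynomial of degree at most $C(j+1)$, $Q_{\gamma,m}$ is a homogeneous polynomial of degree $m+1-n$ (zero if $m<n-1$), and $|P_{\gamma,m}|+|Q_{\gamma,m}|\leq C^{j+1}$ on $\Sph$.
\item[(b)] $\sum_\gamma y^\gamma H_{\gamma,0}(z)=K_0(\MM(y)z)$, and this is the kernel of the multiplier $\langle\BB(y)\xi,\xi\rangle^{-1/2}$. The matrices $\MM,\BB$ are analytic, symmetric and positive definite, and they are multiples of $\Id$ at $y=0$.
\item[(c)] If $\chi\in C_c^\infty(B_\delta)$ equals $1$ near $0$, then $g-\int K(\cdot,y)\chi(y)\d p(y)$ is analytic near $0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\A_i$ and $\nu_i$ be the homogeneous terms of degree $i$ in the Taylor series of $\A$ and $\nu$. For $\omega\in\Sph$ put $\nabla_\omega F:=\nabla F+\ii F\otimes(\omega,0)$.

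\emph{Step 1: the problem on the half-line.} If $F$ depends only on $t$, the strain of $e^{\ii\langle\omega,x\rangle}F$ has at most two nonzero diagonal entries in an orthonormal basis containing $\omega$ and $e_{n+1}$. By (H2) and Korn's inequality, the Hermitian form $\int_0^\infty\langle\A_0\nabla_\omega F,\nabla_\omega F\rangle\d t$ is therefore coercive on $W^{1,2}((0,\infty);\C^{n+1})$. Hence the problem
\begin{equation}\label{e:ode}
\int_0^\infty\langle\A_0\nabla_\omega F+G,\nabla_\omega\zeta\rangle\d t=\int_0^\infty\langle \widetilde G,\zeta\rangle\d t+\langle b,\zeta(0)\rangle\qquad\text{for all }\zeta\in W^{1,2}
\end{equation}
has a unique solution.

Say that a function has \emph{degree} at most $l$ if it is $e^{-t}$ times a polynomial in $(t,\omega)$ of degree at most $l$. The characteristic roots of \eqref{e:ode} are $\pm1$. If $F$ is split into its components along $\omega$, along $e_{n+1}$ and orthogonal to both, the coefficients of the system become independent of $\omega$. Thus, if $G$, $\widetilde G$ and $e^{-t}b$ have degree at most $l$, then $F$ has degree at most $l+C$. For such data, testing with $e^{2st}F$ gives, for some $s_0\in(0,\frac14)$ and all $s\in[0,s_0]$,
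\begin{equation}\label{e:odeest}
\|e^{st}F\|_{W^{1,2}}\leq C\big(\|e^{st}G\|_{L^2}+\|e^{st}\widetilde G\|_{L^2}+|b|\big).
\end{equation}

\emph{Step 2: a formal solution.} We look for $V_j=e^{\ii\langle\omega,x\rangle}F_j$, with $F_j=\sum_{|\alpha|\leq j}x^\alpha F_{j,\alpha}(t,\omega)$, such that
\begin{equation}\label{e:rec}
\diw\Big(\sum_{i=0}^j\A_i\nabla V_{j-i}\Big)=0,\qquad
-\Big(\sum_{i=0}^j\A_i\nabla V_{j-i}\Big)e_{n+1}\Big|_{t=0}=e^{\ii\langle\omega,x\rangle}\nu_j .
\end{equation}
The coefficient of $x^\alpha$ in \eqref{e:rec} is a problem of the form \eqref{e:ode} for $F_{j,\alpha}$. Its data involve the $F_{j,\alpha'}$ with $|\alpha'|>|\alpha|$, and the $F_{j-i,\alpha'}$ with $i\geq1$ and $|\alpha'|\geq|\alpha|-i$. The latter are multiplied by powers of $t$ of order at most $i$. The index $2j-|\alpha|$ of these terms is smaller by at least $1$ and at least $i$, respectively. By induction on this index, the $F_{j,\alpha}$ exist and
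\begin{equation}\label{e:deg}
F_{j,\alpha}\text{ has degree at most }C(2j-|\alpha|+1).
\end{equation}

To estimate them we use a scale of norms of Ovsyannikov type. For $F=\sum x^\alpha F_\alpha(t)$ and $s\in[s_0,2s_0]$ let
\[
\|F\|_s:=\sum_\alpha\alpha!\,s^{-|\alpha|}\|e^{(2s_0-s)t}F_\alpha\|_{L^2(0,\infty)} .
\]
Then $\|\partial_{x_l}F\|_s\leq s\|F\|_s$. For $s<s'$, multiplication by $x_l$ or by $t$ has norm at most $(s'-s)^{-1}$ from $\|\cdot\|_s$ to $\|\cdot\|_{s'}$. We sum \eqref{e:odeest} over $\alpha$. If $s_0$ is small, the terms containing $x$-derivatives of $F_j$ are absorbed, and we get
\[
\|F_j\|_s+\|\nabla F_j\|_s\leq C\sum_{i=1}^j\|\A_i\nabla_\omega F_{j-i}\|_s+C^{j+1}j!\,.
\]
Fix $J\geq1$, and for $j\leq J$ let $a_j$ be the left-hand side with $s=s_0(1+j/J)$. Then
\[
a_j\leq\sum_{i=1}^j(CJ)^ia_{j-i}+C(CJ)^j,
\]
so that $a_j\leq C(2CJ)^j$. Taking $j=J$ and enlarging $C$ at each inequality, we obtain
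\begin{equation}\label{e:Fbound}
\|F_{j,\alpha}(\cdot,\omega)\|_{W^{1,2}(0,\infty)}\leq C^{j+1}\frac{j!}{\alpha!}\leq C^{j+1}(j-|\alpha|)!\,.
\end{equation}
Now expand $F_{j,\alpha}$ in the orthogonal system $e^{-t}L_l(2t)$, where the Laguerre polynomials satisfy $|L_l(2t)|\leq2^le^{2|t|}$ on $\C$. By \eqref{e:deg}, \eqref{e:Fbound} and Cauchy's estimates,
\begin{equation}\label{e:Vbound}
|V_j(X,\omega)|+|\nabla V_j(X,\omega)|\leq C^{j+1}j!\,e^{C|X|}\qquad\text{for all }X\in\C^{n+1}.
\end{equation}

\emph{Step 3: summation.} We choose $R$ large, and then $\delta$ small depending on $R$. For $|\xi|\geq R$ set $\omega=\xi/|\xi|$, $J=\lfloor|\xi|/R\rfloor$ and
\[
U(X,\xi):=\sum_{j\leq J}|\xi|^{-1-j}V_j(|\xi|X,\omega)
=e^{\ii\langle\xi,x\rangle}\sum_{\alpha,m}\mathbf 1_{\{|\xi|\geq R_j\}}\,x^\alpha|\xi|^{-1-m}F_{j,\alpha}(|\xi|t,\omega).
\]
In the last sum $j=|\alpha|+m$ and $R_j:=R\max\{j,1\}$. We have
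\[
\A\nabla U=\sum_{j\leq J}\sum_{i\geq0}|\xi|^{-j}\A_i(X)(\nabla V_j)(|\xi|X,\omega).
\]
The terms with $i+j\leq J$ are governed by \eqref{e:rec}. By \eqref{e:Vbound}, each of the others is bounded by $C(C/R)^j(C|X|)^ie^{C|\xi||X|}$. For complex $|X|<2\delta$ their sum is thus at most $C2^{-J}e^{2C\delta|\xi|}$, and the same bound holds for $e^{\ii\langle\xi,x\rangle}\sum_{j>J}\nu_j$. Hence, for some $c>0$ and all complex $|X|<\delta$,
\begin{equation}\label{e:resid}
|\diw(\A\nabla U)|+\big|(\A\nabla U)e_{n+1}|_{t=0}+e^{\ii\langle\xi,x\rangle}\nu\big|\leq Ce^{-c|\xi|}.
\end{equation}

For $q\in H^{-1/2}(\R^n)$ let $\mathcal Uq:=(2\pi)^{-n}\int_{|\xi|\geq R}U(\cdot,\xi)\hat q(\xi)\d\xi$. By Plancherel's theorem and \eqref{e:Fbound}, the term of index $(\alpha,m)$ maps $H^{-1/2}$ to $W^{1,2}(B_\delta^+)$ with norm at most $C^{j+1}\delta^{|\alpha|-1}R^{-m}$. Therefore $\mathcal U$ is bounded between these spaces. By \eqref{e:resid}, $\mathcal Uq$ solves the system in $B_\delta^+$ with analytic body force, and with traction $q\nu$ plus an analytic function. This is clear if $\hat q$ has compact support, and it follows in general by density. By \eqref{e:weak} and (R1), $u+\mathcal U(\chi p)$ is analytic near $0$. Hence so is $g-\langle\nu,\operatorname{Re}\mathcal U(\chi p)\rangle$.

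\emph{Step 4: the kernel.} On $\{t=0\}$ we have $\mathcal Uq=\sum_{\alpha,m}x^\alpha (I_{\alpha,m}*q)$, where, with $a:=m+1-n$,
\[
I_{\alpha,m}(z)=(2\pi)^{-n}\int_{\Sph}F_{j,\alpha}(0,\omega)\int_{R_j}^\infty e^{\ii s\langle z,\omega\rangle}s^{-a-1}\d s\d\omega .
\]
The expansion of the exponential integral gives, in the sense of distributions,
\[
\int_\rho^\infty e^{\ii s\tau}s^{-a-1}\d s=\epsilon_a(\tau)+\frac{(\ii\tau)^a}{a!}\Big(\frac{\Gamma'(a+1)}{\Gamma(a+1)}-\log\rho\Big)-\sum_{l\geq0,\,l\neq a}\frac{(\ii\tau)^l\rho^{l-a}}{(l-a)\,l!}.
\]
Here $\epsilon_a(\tau)=-(\ii\tau)^a\log(-\ii\tau)/a!$ if $a\geq0$. If $a<0$, then $\epsilon_a(\tau)=(-a-1)!\,(0-\ii\tau)^a$ and the middle term is absent.

The terms other than $\epsilon_a$ are entire. For $\rho=R_j$ they are bounded by $CR_j^{1-a}e^{R_j|\tau|}$. Their total contribution to the kernel is thus dominated by
\[
\sum_{\alpha,m}|x|^{|\alpha|}C^{j+1}R^{-m}R_j^ne^{R_j|z|},
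\]
which converges for complex $|x|,|z|<4\delta$. So they contribute an analytic function in (c).

By the Funk--Hecke formula, $\epsilon_a$ contributes a function $|z|^aP(z/|z|)+Q(z)\log|z|$. Here $P$ is a polynomial whose degree does not exceed that of $F_{j,\alpha}(0,\cdot)$, and $Q$ is a homogeneous polynomial of degree $a$. No term is supported at $z=0$, since $a>-n$. On $\Sph$ we have
\[
|P|+|Q|\leq \frac{C\|F_{j,\alpha}(0,\cdot)\|_{C^n(\Sph)}}{(\max\{a,0\})!}\leq C^{j+1},
\]
by \eqref{e:deg}, \eqref{e:Fbound} and Bernstein's inequality. We take real parts, multiply by $x^\alpha\nu(x)$, and expand this factor in powers of $y$ and $z=x-y$. This gives \eqref{e:K}, (a) and (c).

The terms with $m=0$ in \eqref{e:K} form the kernel of the multiplier $|\xi|^{-1}\langle F^y(0),\nu(y)\rangle$, where $F^y:=\sum_\alpha y^\alpha F_{|\alpha|,\alpha}$. The terms of top degree in $x$ in \eqref{e:rec} show that $F^y$ solves \eqref{e:ode} with $\A(y,0)$ in place of $\A_0$, with $G=\widetilde G=0$ and $b=\nu(y)$. Undoing the linearized flattening map, we obtain a Fourier mode of a homogeneous isotropic half-space under a normal load. By Step~1, rotation invariance and scaling, its normal displacement is a positive constant divided by the length of its wave vector in the tangent plane. So the multiplier is $\langle\BB(y)\xi,\xi\rangle^{-1/2}$, with $\BB$ a positive multiple of $(\Id+\nabla\phi\otimes\nabla\phi)^{-1}$. This proves (b), with $\MM=(\det\BB)^{1/(2n-2)}\BB^{-1/2}$.
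\end{proof}

Multiplying the energy by a constant, we assume from now on that $\MM(0)=\Id$. By (a) and Bernstein's inequality, for small $\delta$ the series \eqref{e:K} can be differentiated term by term, and
\begin{equation}\label{e:Kprime}
\big|\nabla^l_{x,y}\big(K(x,y)-K_0(\MM(y)(x-y))\big)\big|\leq C_l|x-y|^{\frac32-n-l}\qquad\text{for all }l\geq0 .
\end{equation}
The expansion also shows that $K$ is the kernel of a classical pseudodifferential operator of order $-1$ with principal symbol $\langle\BB\xi,\xi\rangle^{-1/2}$ (see \cite[Section~7.1]{HW}).

\begin{lemma}\label{l:positive}
Let $b_k:=\prod_{i=0}^{k-1}(2i+n-1)(2i+1)$. If $\delta$ is small enough, then for all $k\geq0$ and all $x\neq y$ in $B_\delta$
\begin{equation}\label{e:positive}
\Delta_x^kK(x,y)\geq\tfrac12c_nb_k|x-y|^{1-n-2k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Y_l$ be a spherical harmonic of degree $l$, and let $a=m+1-n$. Then $\Delta^k(|z|^a\mathcal Y_l)=\pi_k(a)|z|^{a-2k}\mathcal Y_l$, where
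\[
\pi_k(a)=\prod_{i=0}^{k-1}(2i+l-a)(2i+2-n-l-a)=\prod_{i=0}^{k-1}(2i+n-1-m+l)(2i+1-m-l).
\]
Put $D:=m+l$. If $2i\geq D$, both factors of index $i$ are positive. As $n\geq2$, their product is at most
\[
(2i+n-1+l)(2i+1-l)\leq(2i+n-1)(2i+1).
\]
If $2i<D$, each factor has modulus at most $2D+n$, while $(2i+n-1)(2i+1)\geq(i+1)^2$. If there are $i_0$ indices of this second kind, we get
\begin{equation}\label{e:pik}
|\pi_k(a)|\leq\Big(\frac{(2D+n)^{i_0}}{i_0!}\Big)^2b_k\leq e^{4D+2n}b_k .
\end{equation}

The logarithmic terms are sums of functions $|z|^a\mathcal Y_l\log|z|$ with $a-l$ even and nonnegative; in particular $m\geq1$. Differentiating in $a$ we find
\[
\Delta^k(|z|^a\mathcal Y_l\log|z|)=\big(\pi_k'(a)+\pi_k(a)\log|z|\big)|z|^{a-2k}\mathcal Y_l .
\]
If $2k>a-l$, the factor $2i+l-a$ vanishes for an index of the second kind, and $|\pi_k'(a)|$ is the modulus of the product of the other factors. If $2k\leq a-l$, all indices are of the second kind, and $\pi_k'(a)$ is a sum of $2k\leq m$ products. In both cases $|\pi_k'(a)|\leq me^{4D+2n}b_k$.

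By Proposition~\ref{p:kernel}(a), $H_{\gamma,m}$ contains only harmonics of degree $l\leq C(j+1)$, each of size at most $C^{j+1}$. Thus, with $C$ independent of $k$,
\[
|\Delta^kH_{\gamma,m}(z)|\leq C^{j+1}b_k|z|^{1-n-2k}|z|^{m/2}\qquad\text{for }0<|z|<1 .
\]
Since $H_{0,0}=K_0$, we have $\Delta^kH_{0,0}=c_nb_k|z|^{1-n-2k}$. All the other terms together contribute at most $C\delta^{1/2}b_k|z|^{1-n-2k}$, and \eqref{e:positive} follows.
\end{proof}

We now fix $\delta$ and $0\leq\chi\leq1$, and we write $p$ for $\chi p$. For some $\rho_0>0$ we have $\chi=1$ on $B_{4\rho_0}$ and
\begin{equation}\label{e:bie}
g=Kp+h\quad\text{in }B_{4\rho_0},\qquad \sup_{B_{4\rho_0}}|\nabla^lh|\leq C^{l+1}l!\quad\text{for all }l\geq0 .
\end{equation}
From here on, constants may depend on $u$, on the data and on the chosen point of $\Sigma$.

\subsection{Optimal regularity}

\begin{proposition}\label{p:reg}
Locally on $\Sigma$ we have $g\in C^{1,1/2}$ and $p\in C^{0,1/2}$, and $u$ is $C^{1,1/2}$ up to the boundary.
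\end{proposition}

\begin{proof}
It is enough to argue near the origin, in a neighbourhood which we shrink finitely many times.

The mollifications $g_\varepsilon$ of $g$ are nonnegative, and $\int\eta g_\varepsilon\d p\to p(\eta g)=0$ for every cut-off function $\eta$. As $K$ is positive, $Kp$ is lower semicontinuous, so $\liminf g_\varepsilon\geq Kp+h$ everywhere. By Fatou's lemma, $Kp+h\leq0$ at $p$-almost every point. Then \eqref{e:positive} with $k=0$ gives $p(B_r(x))\leq Cr^{n-1}$. Hence $p$ belongs locally to the Zygmund class $C_*^{-1}$.

Extend $\BB$ to a smooth positive definite field on a large torus, and let $\mathcal P:=-\diw(\BB\nabla\,\cdot\,)$. Let $\tilde p$ have zero mean and differ from $p$ by a smooth function supported outside $B_\delta$. Then $W:=e^{-t\sqrt{\mathcal P}}\mathcal P^{-1/2}\tilde p$ solves the scalar Signorini problem in (R2) near $0$, with obstacle $\tilde\psi:=W(\cdot,0)-g$. By \cite{Se}, $\mathcal P^{-1/2}$ is a classical pseudodifferential operator with the same principal symbol as $K$. Up to a smooth function, $\tilde\psi$ is therefore the image of $p$ under an operator of order $-2$. So, locally,
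\begin{equation}\label{e:boot}
p\in C_*^s\quad\Longrightarrow\quad\tilde\psi\in C_*^{s+2}.
\end{equation}

In particular $\tilde\psi\in C^{0,1/2}$. Choose smooth obstacles with $\tilde\psi-C\varepsilon^{1/2}\leq\tilde\psi_\varepsilon\leq\tilde\psi$ and $\|\tilde\psi_\varepsilon\|_{C^2}\leq C\varepsilon^{-2}$. Let $W_\varepsilon$ be the corresponding solutions in a half ball, equal to $W$ on its spherical boundary. The comparison principle gives $|W-W_\varepsilon|\leq C\varepsilon^{1/2}$, and (R2) gives $|\nabla W_\varepsilon|\leq C\varepsilon^{-2}$ in a smaller half ball. Hence $W\in C^{0,1/5}$, and $p=\sqrt{\mathcal P}\,W(\cdot,0)\in C_*^{-4/5}$.

By \eqref{e:boot} and (R2) we get $W\in C^{1,1/5}$, and so $p\in C^{0,1/5}$. Applying them once more we get $W\in C^{1,1/2}$. This proves the claims on $g$ and $p$. The claim on $u$ follows from (R1).
\end{proof}

In particular $p$ is a continuous function and $gp=0$ pointwise. We keep the notation $Z_u$ for the set $\{g=p=0\}\cap B_{4\rho_0}$ in the chart.

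\section{Quasi-monotonicity formulas}\label{s:mon}

We first prove a quasi-monotonicity property for the size of the pair $(g,p)$. We then use it to construct scalar almost minimizers, to which the comparison argument of \cite{AF} applies.

\subsection{Doubling and unique continuation}
For $x\in B_{\rho_0}$, $0<r\leq\rho_0$ and an integer $k\geq1$ we set
\[
S(x,r):=r^{-n}\int_{B_r(x)}(g+rp)\d y,\qquad T_k(x,r):=\int_{\R^n\setminus B_r(x)}\frac{p(y)}{|y-x|^{n-1+2k}}\d y .
\]

\begin{proposition}\label{p:doubling}
There are constants $C_k$, and a constant $C_0$ independent of $k$, such that for all $k\geq1$, $x\in B_{\rho_0}$ and $0<r\leq\rho\leq\rho_0$
\begin{align}
T_k(x,r)&\leq C_k\,r^{-2k}S(x,r)+C_0^{k+1},\label{e:tail}\\
\rho^{-2k}S(x,\rho)&\leq C_k\big(r^{-2k}S(x,r)+1\big).\label{e:qmS}
\end{align}
\end{proposition}

\begin{proof}
Let $\eta\in C_c^\infty(B_{1/2})$ be nonnegative with integral $1$, and put $\eta_r:=r^{-n}\eta((\cdot-x)/r)$. Testing \eqref{e:bie} with $\Delta^k\eta_r$ gives
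\[
\int g\,\Delta^k\eta_r=\int\Xi\,p+\int\eta_r\Delta^kh,\qquad\Xi(y):=\int K(z,y)\Delta^k\eta_r(z)\d z .
\]
On $B_r(x)$ we have $|\Xi|\leq C_kr^{1-n-2k}$. Outside $B_r(x)$ we integrate by parts, and Lemma~\ref{l:positive} gives $\Xi(y)\geq\frac12c_nb_k(2|y-x|)^{1-n-2k}$. As $p\geq0$, it follows that
\[
c_n2^{-n-2k}b_kT_k(x,r)\leq C_kr^{-2k}S(x,r)+C^{k+1}(2k)!\,.
\]
Since $b_k\geq(2k-1)!$, this proves \eqref{e:tail}.

Put $A:=r^{-2k}S(x,r)+1$. By \eqref{e:tail},
\[
\rho^{1-n}\int_{B_\rho(x)}p\leq S(x,r)+\rho^{2k}T_k(x,r)\leq C_k\rho^{2k}A .
\]
To estimate $g$, let $P$ be the Taylor polynomial of degree $2k-1$ at $x$ of $K(\mathbf 1_{\R^n\setminus B_r(x)}p)+h$. For $y\neq x$, consider the difference between $K(\cdot,y)$ and its Taylor polynomial of that degree at $x$. The mean of its modulus over $B_\rho(x)$ is at most $C_k\rho^{2k}|y-x|^{1-n-2k}$. This follows from \eqref{e:Kprime}: use Taylor's formula if $|y-x|\geq2\rho$, and estimate each term separately otherwise. Moreover, the mean of $K(\mathbf 1_{B_r(x)}p)$ over $B_\rho(x)$ is at most $CS(x,r)$. Therefore
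\[
\rho^{-n}\int_{B_\rho(x)}|g-P|\leq C_k\rho^{2k}A\qquad\text{for all }\rho\in[r,\rho_0].
\]
For $\rho=r$ this gives $\sup_{B_r(x)}|P|\leq C_kr^{2k}A$. Hence $\sup_{B_\rho(x)}|P|\leq C_k\rho^{2k}A$, and \eqref{e:qmS} follows.
\end{proof}

\begin{theorem}[Strong unique continuation]\label{t:ucp}
Suppose that $g$ and $p$ do not both vanish identically on $\Sigma$. Then there are $k\geq1$ and $r_0,C>0$ such that for all $x\in B_{r_0}$, $0<r\leq r_0$ and $r\leq\rho\leq\rho_0$
\begin{equation}\label{e:doubling}
r^{2k}\leq S(x,r),\qquad S(x,\rho)\leq C\Big(\frac\rho r\Big)^{2k}S(x,r),\qquad r^{2k}T_k(x,r)\leq CS(x,r).
\end{equation}
\end{theorem}

\begin{proof}
Suppose that $x\in B_{\rho_0}$ satisfies
\begin{equation}\label{e:flat}
\liminf_{r\downarrow0}r^{-2k}S(x,r)=0\qquad\text{for every }k .
\end{equation}
Then \eqref{e:tail} gives $\int|y-x|^{1-n-2k}p(y)\d y\leq C_0^{k+1}$ for every $k$. Letting $k\to\infty$, we find that $p=0$ in $B_{\rho_1}(x)$, where $\rho_1:=\min\{\rho_0,C_0^{-1/2}\}$. By (R1), $g$ is analytic in this ball, and by \eqref{e:flat} it vanishes there. Thus $B_{\rho_1}(x)\subset Z_u$.

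Interior points of $Z_u$ satisfy \eqref{e:flat}, and $\rho_1$ does not depend on $x$. So if the origin is a limit of interior points of $Z_u$, it is an interior point. The origin was an arbitrary point of $\Sigma$, hence the interior of $Z_u$ is closed in $\Sigma$. By connectedness and our assumption, it is empty.

Consequently \eqref{e:flat} fails at $x=0$, and there is $k$ with $r^{-2k}S(0,r)\to\infty$ as $r\downarrow0$. For $x\in B_{r_0}$ we have $S(x,2r_0)\geq2^{-n}S(0,r_0)$. If $r_0$ is small, \eqref{e:qmS} with $\rho=2r_0$ therefore gives the first inequality in \eqref{e:doubling}. The other two then follow from Proposition~\ref{p:doubling}.
\end{proof}

In the rest of the paper we work under the assumption of Theorem~\ref{t:ucp}, with $k$ fixed. The points $x,x'$ always lie in $B_{r_0}$ and $r\leq r_0$. We shall decrease $r_0$ finitely many times.

\subsection{Scalar extensions}
As in \cite{AF}, we freeze the operator by an affine change of variables. Let $\LL(x):=\MM(x)^{-1}$. We may assume that $\|\LL-\Id\|\leq\frac1{10}$ on $B_{r_0}$. Set
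\[
g_{x,r}(y):=\frac{g(x+r\LL(x)y)}{S(x,r)},\qquad p_{x,r}(y):=r\det\LL(x)\,\frac{p(x+r\LL(x)y)}{S(x,r)} .
\]
By \eqref{e:doubling},
\begin{equation}\label{e:norm}
\int_{B_7}g_{x,r}+\int_{\R^n}\frac{p_{x,r}(z)}{(1+|z|)^{n-1+2k}}\d z\leq C,\qquad\int_{B_{1/4}}(g_{x,r}+p_{x,r})\geq C^{-1}.
\end{equation}

\begin{proposition}\label{p:ext}
There are functions $v_{x,r}$ with trace $g_{x,r}$ on $B_4$ and $\|v_{x,r}\|_{W^{1,2}(B_4^+)}\leq C$, such that for all test functions $\zeta$ in $B_4^+$
\begin{equation}\label{e:ext}
\Big|\int_{B_4^+}\langle\nabla v_{x,r},\nabla\zeta\rangle\d Y-\int_{B_4}p_{x,r}\zeta\d y\Big|\leq Cr^{1/2}\|\nabla\zeta\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\LL=\LL(x)$. Equation \eqref{e:bie} becomes $g_{x,r}=\widetilde Kp_{x,r}+\tilde h$, where
\[
\widetilde K(y,z):=r^{n-1}K(x+r\LL y,x+r\LL z).
\]
Since $S(x,r)\geq r^{2k}$, we have $|\nabla^{2k+1}\tilde h|\leq Cr$ on $B_7$. Let $R\in\{4,6\}$, $|y|\leq R$, and let $z\in\operatorname{spt}p_{x,r}$ with $|z|\geq R+1$. Then $r|z|\leq C$, and \eqref{e:Kprime} gives
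\begin{equation}\label{e:far}
\big|\nabla_y^{2k+1}\big(\widetilde K(y,z)-K_0(y-z)\big)\big|\leq C(r|z|)^{1/2}|z|^{-n-2k}\leq Cr^{1/2}|z|^{1-n-2k}.
\end{equation}

We first bound the energy of $q:=\mathbf 1_{B_5}p_{x,r}$. By \eqref{e:norm} and \eqref{e:far}, the function $g_{x,r}-\widetilde K(\mathbf 1_{B_7}p_{x,r})$ has bounded $L^1$ norm and bounded derivatives of order $2k+1$ on $B_6$. Hence it is bounded there. On $\{q>0\}$ we have $g_{x,r}=0$, so Lemma~\ref{l:positive} with $k=0$ gives $K_0q\leq C$ on that set. Therefore
\[
\|q\|_{H^{-1/2}}^2\leq C\int qK_0q\leq C,\qquad\|K_0q\|_{W^{1,2}(B_4^+)}\leq C .
\]

Next we claim that
\begin{equation}\label{e:near}
\|(\widetilde K-K_0)q\|_{H^{1/2}(B_4)}\leq Cr^{1/2}.
\end{equation}
Multiply the kernel by cut-off functions in $y$ and $z$, equal to $1$ on $B_5$ and supported in $B_6$, and split it into two parts. The first part is
\[
K_0\big(\MM(x+r\LL z)\LL(y-z)\big)-K_0(y-z).
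\]
It is homogeneous of degree $1-n$ in $y-z$, and it is $O(r)$ in every $C^l$ norm as a function of $z$ and of the direction of $y-z$. So it defines an operator of order $-1$, with norm $O(r)$ from $H^{-1/2}$ to $H^{1/2}$. By \eqref{e:Kprime}, the second part and its first derivatives are bounded by $Cr^{1/2}|y-z|^{1/2-n}$. By Schur's test, the corresponding operator and its adjoint map $L^2$ to $H^1$ with norm $O(r^{1/2})$. Interpolation proves \eqref{e:near}.

By \eqref{e:norm} and \eqref{e:far}, the derivatives of order $2k+1$ of $(\widetilde K-K_0)(p_{x,r}-q)+\tilde h$ are $O(r^{1/2})$ on $B_4$. Following \cite{GP}, we extend the Taylor polynomial of degree $2k$ of this function at $0$ to a harmonic polynomial $P$ that is even in $t$. The function $w:=K_0p_{x,r}+P$ is harmonic in $B_4^+$ and satisfies
\[
-\partial_tw=p_{x,r}\quad\text{on }B_4,\qquad\|g_{x,r}-w\|_{H^{1/2}(B_4)}\leq Cr^{1/2}.
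\]

It remains to bound $w$. The function $w-K_0q$ is harmonic and even in $t$ in $\{|Y|<5\}$. Its derivatives of order $2k+1$ are bounded in $B_4^+$ by \eqref{e:norm}, and its trace is bounded in $L^1(B_4)$. Its Taylor polynomial of degree $2k$ is harmonic and even, so it is determined by its trace, and hence it is bounded. Thus $w-K_0q$ is bounded in $C^1(B_4^+)$. We obtain $v_{x,r}$ by adding to $w$ an extension of $g_{x,r}-w$ with $W^{1,2}$ norm $O(r^{1/2})$.
\end{proof}

Since $p_{x,r}\geq0$ and $p_{x,r}g_{x,r}=0$, inequality \eqref{e:ext} implies that
\begin{equation}\label{e:almostVI}
\int_{B_4^+}\langle\nabla v_{x,r},\nabla\zeta\rangle\d Y\geq-Cr^{1/2}\|\nabla\zeta\|_{L^2}\qquad\text{if }v_{x,r}+\zeta\geq0\text{ on }B_4 .
\end{equation}
The extensions are not unique, but they are compatible with changes of centre and scale.

\begin{lemma}\label{l:change}
There is $\theta=\theta(n)\in(0,\frac12]$ with the following property. Let $\tau\in(0,1]$ and $x'=x+r\LL(x)y$ with $|y|\leq\frac14$. Set
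\[
\Psi(z,t):=\big(y+\tau\LL(x)^{-1}\LL(x')z,\ \tau t\big),\qquad a:=\frac{S(x,r)}{S(x',\tau r)}.
\]
Then $C_\tau^{-1}\leq a\leq C_\tau$ and
\[
\|v_{x',\tau r}-a\,v_{x,r}\circ\Psi\|_{W^{1,2}(B_2^+)}\leq C_\tau r^\theta .
\]
\end{lemma}

\begin{proof}
The bounds on $a$ follow from \eqref{e:doubling}. The difference $V:=v_{x',\tau r}-a\,v_{x,r}\circ\Psi$ is bounded in $W^{1,2}(B_3^+)$ and has zero trace on $B_3$. We have $\LL(x)^{-1}\LL(x')=\Id+O(r)$, and $a\tau\,p_{x,r}\circ\Psi$ equals $p_{x',\tau r}$ times a constant $1+O(r)$. Hence \eqref{e:ext} gives
\[
\Big|\int\langle\nabla V,\nabla\zeta\rangle\Big|\leq C_\tau r^{1/2}\|\nabla\zeta\|_{L^2}
\]
for all test functions $\zeta$ in $B_3^+$.

Extend $V$ by zero to $\{|Y|<3\}$, and let $\bar V$ be the harmonic function with the same boundary values. Then $\|V-\bar V\|_{W^{1,2}}\leq C_\tau r^{1/2}$. So $\bar V$ is bounded in $L^2$, and its $L^2$ norm in the lower half ball is at most $C_\tau r^{1/2}$. The three-balls inequality, applied along a finite chain of balls, gives $|\bar V|+|\nabla\bar V|\leq C_\tau r^\theta$ on $\{|Y|\leq2\}$.
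\end{proof}

We introduce the bulk and boundary energies
\[
\EEE_v(\rho):=\int_{B_\rho^+}|\nabla v|^2\d Y,\qquad\HHH_v(\rho):=\int_{\partial^+B_\rho}v^2\d\HH^n .
\]

\begin{lemma}\label{l:compact}
Let $x_j\in B_{r_0}$ and $r_j\to0$. A subsequence of $v_{x_j,r_j}$ converges in $W^{1,2}(B_\rho^+)$, for all $\rho<4$, to a solution $w\not\equiv0$ of the Signorini problem for the Laplacian with zero obstacle in $B_4^+$. Moreover $\HHH_w(\rho)>0$ for all $\rho\in(0,4)$.
\end{lemma}

\begin{proof}
Let $w$ be a weak limit of $v_j:=v_{x_j,r_j}$, and let $0\leq\eta\leq1$ be a smooth test function. Inequality \eqref{e:almostVI} with $\zeta=\eta(w-v_j)$ gives $\limsup\int\eta|\nabla v_j|^2\leq\int\eta|\nabla w|^2$. So the convergence is locally strong.

If $w+\zeta\geq0$ on $B_4$, take $\eta=1$ on the support of $\zeta$ and use $\zeta+\eta(w-v_j)$ in \eqref{e:almostVI}. In the limit $\int\langle\nabla w,\nabla\zeta\rangle\geq0$, so $w$ is a solution. By \eqref{e:norm}, \eqref{e:ext} and the trace inequality,
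\[
C^{-1}\leq\|v_j\|_{W^{1,2}(B_{1/2}^+)}+r_j^{1/2},
\]
so $w\not\equiv0$. If $\HHH_w(\rho)=0$, then $w=0$ in $B_\rho^+$ by minimality, and hence everywhere by analyticity.
\end{proof}

In particular, after decreasing $r_0$,
\begin{equation}\label{e:Hlow}
C^{-1}\leq\HHH_{v_{x,r}}(\rho)\leq C\qquad\text{for }\rho\in\{1,2\}.
\end{equation}

\subsection{Weiss' and Almgren's quasi-monotonicity formulas}
For $\kappa\geq0$ consider the Weiss energy
\[
\Phi_v^\kappa(\rho):=\frac{\EEE_v(\rho)}{\rho^{n-1+2\kappa}}-\kappa\,\frac{\HHH_v(\rho)}{\rho^{n+2\kappa}} .
\]

\begin{proposition}\label{p:Weiss}
Let $v=v_{x,r}$ and $0\leq\kappa\leq\bar\kappa$. Then, with constants depending also on $\bar\kappa$,
\[
\Phi_v^\kappa(2)-\Phi_v^\kappa(1)\geq C^{-1}\int_{B_2^+\setminus B_1^+}\big(\langle\nabla v,Y\rangle-\kappa v\big)^2\d Y-Cr .
\]
\end{proposition}

\begin{proof}
For a.e.\ $\rho\in(1,2)$ the $\kappa$-homogeneous extension
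\[
w_\rho(Y):=(|Y|/\rho)^\kappa\, v(\rho Y/|Y|)
\]
belongs to $W^{1,2}(B_\rho^+)$ and is nonnegative on $B_\rho$. With $\nabla_T$ the gradient tangential to the sphere,
\[
\EEE_{w_\rho}(\rho)=\frac\rho{n-1+2\kappa}\int_{\partial^+B_\rho}\Big(|\nabla_Tv|^2+\frac{\kappa^2}{\rho^2}v^2\Big)\d\HH^n .
\]
The functions $\EEE_v$ and $\HHH_v$ are absolutely continuous, with
\[
\EEE_v'(\rho)=\int_{\partial^+B_\rho}|\nabla v|^2,\qquad\HHH_v'(\rho)=\frac n\rho\HHH_v(\rho)+\frac2\rho\int_{\partial^+B_\rho}v\langle\nabla v,Y\rangle .
\]
Combining these formulas we obtain Weiss' identity
\[
(\Phi_v^\kappa)'(\rho)=\frac{n-1+2\kappa}{\rho^{n+2\kappa}}\big(\EEE_{w_\rho}(\rho)-\EEE_v(\rho)\big)+\frac1{\rho^{n+1+2\kappa}}\int_{\partial^+B_\rho}\big(\langle\nabla v,Y\rangle-\kappa v\big)^2\d\HH^n .
\]
The function $\zeta:=(w_\rho-v)\mathbf 1_{B_\rho^+}$ is admissible in \eqref{e:almostVI}. Therefore
\[
\EEE_{w_\rho}(\rho)-\EEE_v(\rho)\geq\|\nabla\zeta\|_{L^2}^2-Cr^{1/2}\|\nabla\zeta\|_{L^2}\geq-Cr .
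\]
Integrating over $(1,2)$ we conclude.
\end{proof}

We define the frequency and its corrected version by
\[
\kappa(x,r):=\frac{\EEE_{v_{x,r}}(1)}{\HHH_{v_{x,r}}(1)},\qquad N(x,r):=\kappa(x,r)+C_*r^\theta .
\]
They are bounded by \eqref{e:Hlow}. A radius is called \emph{dyadic} if it is an integer power of $2$.

\begin{theorem}[Almgren's quasi-monotonicity formula]\label{t:freq}
If $C_*$ is large enough, then for $x\in B_{r_0}$ and $2r\leq r_0$
\begin{equation}\label{e:freq}
N(x,2r)-N(x,r)\geq C^{-1}\int_{B_2^+\setminus B_1^+}\big(\langle\nabla v_{x,r},Y\rangle-\kappa(x,r)v_{x,r}\big)^2\d Y+r^\theta .
\end{equation}
Moreover, $N(x,r)\geq\frac32$ if $x\in Z_u$ and $r$ is dyadic.
\end{theorem}

\begin{proof}
Let $v=v_{x,r}$ and $\kappa=\kappa(x,r)$. Then $\Phi_v^\kappa(1)=0$ and
\[
\Phi_v^\kappa(2)=\frac{\HHH_v(2)}{2^{n+2\kappa}}\Big(\frac{2\EEE_v(2)}{\HHH_v(2)}-\kappa\Big).
\]
Lemma~\ref{l:change} at scale $2r$, with $y=0$ and $\tau=\frac12$, and \eqref{e:Hlow} give
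\[
\frac{2\EEE_v(2)}{\HHH_v(2)}=\kappa(x,2r)+O(r^\theta).
\]
Thus \eqref{e:freq} follows from Proposition~\ref{p:Weiss}.

Now let $x\in Z_u$. As $r\downarrow0$ along dyadic radii, $N(x,r)$ decreases to some $\kappa_0$. By \eqref{e:freq}, every limit of $v_{x,r}$ is $\kappa_0$-homogeneous in $B_2^+\setminus B_1^+$. Hence $\HHH_{v_{x,r}}(2)/\HHH_{v_{x,r}}(1)\to2^{n+2\kappa_0}$. By Lemma~\ref{l:change}, the quantity $m(r):=S(x,r)^2\HHH_{v_{x,r}}(1)$ then satisfies $m(2r)/m(r)\to2^{2\kappa_0}$. On the other hand, $g$, $\nabla g$ and $p$ vanish at $x$, so Proposition~\ref{p:reg} gives $m(r)\leq Cr^3$. Therefore $\kappa_0\geq\frac32$.
\end{proof}

\begin{remark}\label{r:limit}
Let $r_j\to0$ be dyadic, and let $v_{x_j,r_j}\to w$ as in Lemma~\ref{l:compact}. Let $x_j'=x_j+r_j\LL(x_j)y_j$, with $|y_j|\leq\frac14$ and $y_j\to y$. By Lemma~\ref{l:change}, for every $\tau\in(0,1]$
\[
N(x_j',\tau r_j)\longrightarrow N_w(y,\tau):=\frac{\tau\,\EEE_{w(y+\cdot)}(\tau)}{\HHH_{w(y+\cdot)}(\tau)} .
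\]
If $x_j'\in Z_u$, then $N_w(y,\tau)\geq\frac32$ for all dyadic $\tau\leq1$. This forces $w(y)=0$ and $\nabla w(y)=0$. Indeed, $w$ is $C^1$ up to $B_4$ by (R2), and otherwise $N_w(y,\tau)$ would tend to $0$ or $1$ as $\tau\downarrow0$.
\end{remark}

\section{Free boundary analysis}\label{s:fb}

We now follow the strategy of \cite{NV,DMSV,FS18}. We include the covering argument, since our frequency is built from a different function at each point and scale. For a measure $\mm$ on $\R^n$ let
\[
\beta_\mm(z,t)^2:=\inf_\Pi\ t^{-n-1}\int_{B_t(z)}\dist(\cdot,\Pi)^2\d\mm,
\]
where $\Pi$ ranges over the affine $(n-1)$-planes. We use the following results.
\begin{itemize}
\item[(R3)] (\cite[Theorem~3.4]{NV}) There are $\varepsilon_n,D_n>0$ with the following property. Let $B_{t_i}(y_i)\subset B_2$ be disjoint balls, and let $\mm=\sum t_i^{n-1}\delta_{y_i}$. If
\[
\int_{B_\sigma(y)}\int_0^\sigma\beta_\mm(z,t)^2\frac{\d t}t\d\mm(z)\leq\varepsilon_n\sigma^{n-1}\qquad\text{for all }B_\sigma(y)\subset B_2,
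\]
then $\mm(B_1)\leq D_n$.
\item[(R4)] (\cite{AT}) Let $E$ be a Borel set with $\HH^{n-1}(E)<\infty$, and let $\mm$ be the restriction of $\HH^{n-1}$ to $E$. If $\int_0^1\beta_\mm(z,t)^2\frac{\d t}t<\infty$ for $\mm$-a.e.\ $z$, then $E$ is countably $\HH^{n-1}$-rectifiable.
\end{itemize}
Put $Z_0:=Z_u\cap B_{r_0}$. For small dyadic $s$ set $I(x,s):=N(x,8s)$. This function is bounded, and nondecreasing in $s$.

\begin{lemma}\label{l:plane}
For every $x\in Z_0$ and every sufficiently small dyadic $s$ there is an affine $(n-1)$-plane $\Pi_{x,s}\subset\R^n$ such that
\[
\dist(x',\Pi_{x,s})^2\leq Cs^2\big(I(x',2s)-I(x',s)\big)\qquad\text{for all }x'\in Z_0\cap B_s(x).
\]
The constant and the threshold for $s$ do not depend on $x$.
\end{lemma}

\begin{proof}
Let $r=8s$ and $v=v_{x,r}$. Let $\mathcal O\subset\R^{n+1}$ be the ball with centre $(0,\frac32)$ and radius $\frac15$. Write $x'=x+r\LL(x)y$, so that $|y|\leq\frac14$. For $\tau=1$ and small $r$, the map $\Psi$ of Lemma~\ref{l:change} sends $B_2^+\setminus B_1^+$ onto a set containing $\mathcal O$. That lemma and \eqref{e:freq} give
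\begin{equation}\label{e:deficit}
\mathcal F\big(y,\kappa(x',r)\big)\leq C\big(I(x',2s)-I(x',s)\big),
\end{equation}
where
\[
\mathcal F(y,\kappa):=\int_{\mathcal O}\big(\langle\nabla v,Y-(y,0)\rangle-\kappa v\big)^2\d Y .
\]
The function $\mathcal F$ is a nonnegative quadratic polynomial on $\R^n\times\R$. Its quadratic part is
\[
\mathcal Q(y,\kappa)=\int_{\mathcal O}\big(\langle\nabla v,(y,0)\rangle+\kappa v\big)^2\d Y .
\]

We claim that the two largest eigenvalues of $\mathcal Q$ are at least $C^{-1}$ when $s$ is small. Otherwise, Lemma~\ref{l:compact} gives a limit $w\not\equiv0$ such that $\langle\nabla w,(y,0)\rangle+\kappa w=0$ for all $(y,\kappa)$ in an $n$-dimensional subspace. This holds in $\mathcal O$, and so in $B_4^+$ by analyticity. The subspace does not contain $(0,1)$, so it is a graph over $\R^n$. Thus $w(z,t)=e^{\langle\ell,z\rangle}\varphi(t)$ for some $\ell\in\R^n$, with $\varphi''+|\ell|^2\varphi=0$. By Remark~\ref{r:limit}, $\varphi(0)=\varphi'(0)=0$. Hence $w\equiv0$, a contradiction.

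Let $(y_*,\kappa_*)$ minimize $\mathcal F$, and let $V$ be spanned by eigenvectors of $\mathcal Q$ for its $n-1$ smallest eigenvalues. Then
\[
\mathcal F(y,\kappa)\geq\mathcal Q(y-y_*,\kappa-\kappa_*)\geq C^{-1}\dist\big((y,\kappa),(y_*,\kappa_*)+V\big)^2 .
\]
The projection of $(y_*,\kappa_*)+V$ onto $\R^n$ lies in an $(n-1)$-plane. Its image under $y\mapsto x+r\LL(x)y$ has the required property, by \eqref{e:deficit}.
\end{proof}

\begin{lemma}\label{l:split}
Given $\varepsilon>0$ and a dyadic $\tau\in(0,1)$, there are $\vartheta,s_1>0$ with the following property. Let $x\in Z_0$, let $s\leq s_1$ be dyadic, and let $\Theta\in\R$. Suppose that $F\subset Z_0\cap B_s(x)$ is not contained in the $\tau s$-neighbourhood of any affine $(n-2)$-plane, and that
\[
\Theta-\vartheta\leq I(\cdot,s)\leq I(\cdot,2s)\leq\Theta\qquad\text{on }F .
\]
Then $I(x',\tau s)\geq\Theta-\varepsilon$ for all $x'\in Z_0\cap B_s(x)$.
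\end{lemma}

\begin{proof}
Suppose that the claim fails along sequences $\vartheta_j,s_j\to0$, with data $x_j,F_j,\Theta_j,x_j'$. Up to a subsequence, $v_{x_j,8s_j}\to w$ and $\Theta_j\to\Theta\geq\frac32$.

Each $F_j$ contains $n$ points such that each of them, after the first, is at distance at least $\tau s_j$ from the affine span of the previous ones. After rescaling, they converge to affinely independent points $y_1,\dots,y_n$, which span an $(n-1)$-plane $\Pi$. By \eqref{e:deficit} and analyticity,
\[
\langle\nabla w,Y-(y_i,0)\rangle=\Theta w\qquad\text{in }B_4^+,\quad i=1,\dots,n.
\]
So $w$ is invariant along $\Pi$ and $\Theta$-homogeneous about its points. Being harmonic, it has the form $w(z,t)=\operatorname{Re}\big(c\,(d_\Pi(z)+\ii t)^\Theta\big)$, where $d_\Pi$ is the signed distance from $\Pi$ and $c\in\C\setminus\{0\}$. In particular $\nabla w\neq0$ outside $\Pi$.

By Remark~\ref{r:limit}, any limit $y$ of the rescaled points $x_j'$ lies in $\Pi$, and $N_w(y,\tau)\leq\Theta-\varepsilon$. But $w$ is a solution which is $\Theta$-homogeneous about $y$, so $N_w(y,\tau)=\Theta$. This is a contradiction.
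\end{proof}

\begin{proposition}\label{p:cover}
There are $C,s_1>0$ such that, for all $x\in Z_0$, all dyadic $s\leq s_1$ and all $\rho\in(0,s]$, the set $Z_0\cap B_s(x)$ is covered by at most $C(s/\rho)^{n-1}$ balls of radius $\rho$.
\end{proposition}

\begin{proof}
We shall fix $\varepsilon$ in Step~2 and a dyadic $\tau\leq\frac14$ in Step~3. Lemma~\ref{l:split} then provides $\vartheta$ and $s_1$, and we take $s_1$ so small that Lemma~\ref{l:plane} applies up to radius $4s_1$. It is enough to treat the case in which $\rho/s$ is a power of $\tau$. Keeping $\rho$ fixed, call a triple $(E,x,s)$ \emph{$\Theta$-admissible} if $s=\tau^{-l}\rho\leq s_1$ for some integer $l\geq0$, and
\[
x\in E\subset Z_0\cap B_s(x),\qquad I(\cdot,4s)\leq\Theta\quad\text{on }E .
\]

\emph{Step 1: a stopping procedure.} Let $(E,x,s)$ be $\Theta$-admissible. Call a ball $B_t(y)$ \emph{final} if $t=\rho$, or if
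\[
F(y,t):=\{x'\in E\cap B_t(y):I(x',t)>\Theta-\vartheta\}
\]
lies in the $\tau t$-neighbourhood of an affine $(n-2)$-plane. Generation $0$ consists of $B_s(x)$. Suppose that generation $l$ has been defined, with radius $t=\tau^ls$. Consider the points of $E$ which lie in no final ball of generation at most $l$. Generation $l+1$ consists of the balls of radius $\tau t$ centred at a maximal $\tau t$-separated subset of these points.

The procedure ends, and the final balls $B_{t_i}(y_i)$ cover $E$. By construction,
\begin{equation}\label{e:sep}
|y_i-y_l|\geq\max\{t_i,t_l\}\qquad\text{for }i\neq l .
\end{equation}
If $B_s(x)$ is not final, each $y_i$ lies in a ball of radius $t_i/\tau$ which is not final. Lemma~\ref{l:split} then gives
\begin{equation}\label{e:pinch}
I(y_i,4s)-I(y_i,t_i)\leq\varepsilon .
\end{equation}

\emph{Step 2: packing.} We claim that $\sum t_i^{n-1}\leq C_1s^{n-1}$, where $C_1:=2^{n-1}D_n+1$. We may assume that there are at least two final balls. Let $\mm:=\sum t_i^{n-1}\delta_{y_i}$. We prove by induction on the dyadic radius $t\leq s$ that
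\begin{equation}\label{e:pack}
\mm(B_t(y))\leq C_1t^{n-1}\qquad\text{whenever $B_t(y)$ contains at least two centres.}
\end{equation}
For $t\leq\rho/2$ there are no such balls. Assume \eqref{e:pack} for all dyadic radii less than $t$. By \eqref{e:sep} and a covering with smaller balls, every ball of radius $\sigma\leq8t$ containing two centres has measure at most $C(n)\sigma^{n-1}$. The same bound holds for $B_\sigma(y_i)$ if $t_i<\sigma\leq8t$.

For dyadic $t'\leq2t$ put $D(y_i,t'):=I(y_i,2t')-I(y_i,t')$ if $t'>t_i$, and $D(y_i,t'):=0$ otherwise. If $B_{t'}(y_i)$ contains no other centre, then $\beta_\mm(y_i,t')=0$. Otherwise, by \eqref{e:sep}, all the centres $y_l$ in it have $t_l<t'$. In both cases Lemma~\ref{l:plane} gives
\[
\beta_\mm(y_i,t')^2\leq C(t')^{1-n}\int_{B_{t'}(y_i)}D(\cdot,t')\d\mm .
\]
Let $B_\sigma(y')\subset B_{2t}(y)$. By Fubini's theorem, the measure bounds above and \eqref{e:pinch},
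\[
\int_{B_\sigma(y')}\int_0^\sigma\beta_\mm(z,t')^2\frac{\d t'}{t'}\d\mm(z)\leq C\int_{B_{3\sigma}(y')}\sum_{\substack{t'<2\sigma\\ t'\text{ dyadic}}}D(\cdot,t')\d\mm\leq C\varepsilon\,\mm(B_{3\sigma}(y')).
\]
The left-hand side vanishes unless $B_{3\sigma}(y')$ contains two centres. So it is always at most $C\varepsilon\sigma^{n-1}$, with $C$ independent of $\varepsilon$, $\tau$ and $\vartheta$. We fix $\varepsilon$ so that $C\varepsilon\leq\varepsilon_n$. The balls $B_{t_i/2}(y_i)$ with $y_i\in B_t(y)$ are disjoint and contained in $B_{2t}(y)$. Applying (R3) to them, after rescaling, we obtain \eqref{e:pack}. The case $t=s$ is the claim.

\emph{Step 3: iteration.} Let $t_i>\rho$. We cover $F(y_i,t_i)$ by at most $C(n)\tau^{2-n}$ balls of radius $\tau t_i$ centred in it. Over all $i$, this yields $\Theta$-admissible triples whose radii $s'$ satisfy
\[
\sum(s')^{n-1}\leq C(n)C_1\tau s^{n-1}\leq\tfrac12s^{n-1},
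\]
once $\tau=\tau(n)$ is fixed small enough. We cover $(E\cap B_{t_i}(y_i))\setminus F(y_i,t_i)$ by at most $C(n)\tau^{-n}$ balls of radius $\tau t_i$ centred in it. As $4\tau\leq1$, this yields $(\Theta-\vartheta)$-admissible triples.

We repeat the whole construction on the new $\Theta$-admissible triples until none is left, and sum the geometric series. In this way $E$ is covered by balls of radius $\rho$ and by the sets of $(\Theta-\vartheta)$-admissible triples. The sum of the $(n-1)$-th powers of all their radii is at most $C(n)s^{n-1}$.

Finally, start from $E=Z_0\cap B_s(x)$ and from an upper bound $\Theta_0$ for $I$. Since $I>0$, after $\lceil\Theta_0/\vartheta\rceil$ rounds only balls of radius $\rho$ remain. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let first $n\geq2$. The regularity of $u$ is Proposition~\ref{p:reg}. Since $p$ is continuous and vanishes on $\{g>0\}$, we have $\Gamma_u\subset Z_u$. If $Z_u=\Sigma$, then $\Lambda_u=\Sigma$ and $\Gamma_u=\emptyset$. Otherwise Theorem~\ref{t:ucp} and Proposition~\ref{p:cover} apply in a chart centred at any point of $Z_u$, and (i) follows by compactness.

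To prove (ii), work in such a chart and let $\mm$ be the restriction of $\HH^{n-1}$ to $Z_0$. By Proposition~\ref{p:cover}, $\mm$ is finite and $\mm(B_t(z))\leq Ct^{n-1}$ for $z\in Z_0$ and small $t$. For each small dyadic $t$ choose a maximal $\frac t2$-separated set $\mathcal N_t\subset Z_0$, and put
\[
D_t(z):=t^{-2}\sum_{y\in\mathcal N_t}\mathbf 1_{B_t(y)}(z)\dist(z,\Pi_{y,t})^2 .
\]
The balls in this sum have bounded overlap. By Lemma~\ref{l:plane} and the boundedness of $I$, we have $\sum_tD_t\leq C$ on $Z_0$. Each ball $B_{t/2}(z)$ with $z\in Z_0$ lies in $B_t(y)$ for some $y\in\mathcal N_t$. Hence
\[
\beta_\mm(z,t/2)^2\leq Ct^{1-n}\int_{B_{t/2}(z)}D_t\d\mm .
\]
By Fubini's theorem,
\[
\int\sum_t\beta_\mm(z,t/2)^2\d\mm(z)\leq C\int\sum_tD_t\d\mm<\infty .
\]
Thus $Z_0$ is rectifiable by (R4), which proves (ii). Finally, a set whose topological boundary has locally finite $\HH^{n-1}$ measure has locally finite perimeter in $\Sigma$.

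Let now $n=1$. Extend $u$ and $f$ to $\Omega\times(-1,1)$ with zero third component, and let $u$ and all the data be independent of $X_3$. The extension satisfies \eqref{e:VI}. Indeed, we may apply the plane inequality on each slice, and the only additional term, $\lambda\diw u\,\partial_3v_3$, has zero integral. By the case $n=2$, $u$ is $C^{1,1/2}$, and either $Z_u=\Sigma$ or $Z_u\times(-1,1)$ has locally finite length. In the latter case $Z_u$ is locally finite.
\end{proof}

\begin{remark}\label{r:final}
Analyticity cannot be replaced by smoothness. If $f=0$ and $\psi\geq0$, then $u=0$ is a solution and $\Lambda_u=\{\psi=0\}$. For $\psi\in C^\infty$ this can be any closed subset of $\Sigma$. The choice $\psi=x_1^2$ in a chart shows that the dimension $n-1$ is attained with analytic data.

Isotropy is used to identify the frozen boundary operator with $(-\Delta)^{-1/2}$. Both Lemma~\ref{l:positive} and the scalar extensions depend on this, and our argument does not cover general anisotropic materials.
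\end{remark}

\end{document}
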